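\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{thmA}{Theorem \ref{main}}
\newtheorem*{corA}{Corollary \ref{coherent}}
\newtheorem*{thmB}{Theorem \ref{cocycles}}
\newtheorem*{thmC}{Theorem \ref{wirtinger}}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{ej}[lemma]{Example}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\D{\mathcal{D}}
\def\U{\mathcal{U}}
\def\F{\mathcal{F}}
\def\A{\mathcal{A}}
\def\HH{\mathbf{H}}
\def\pe{\mathcal{P}}
\def\kp{\mathcal{K}_{\mathcal{P}}}
\def\FP{\mathrm{FP}}
\DeclareMathOperator{\cd}{cd}

\begin{document}

\title[Finite hierarchies for $2$-complexes]{Finite hierarchies for $2$-complexes with vanishing second $L^2$-Betti number}
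\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the fundamental group of a finite $2$-complex with vanishing second $L^2$-Betti number has a finite hierarchy: it is built from the trivial group by finitely many amalgamated products and HNN extensions along finitely generated subgroups. It follows from our methods that every group of geometric dimension two with vanishing second $L^2$-Betti number is coherent, as predicted by conjectures of Gromov and Wise. The proof rests on a splitting theorem for cohomology classes with coefficients in the Linnell division ring. As an application, we show that in the group of any generalized Wirtinger presentation the intersection of the derived series is perfect, and the quotient by it is finitely presented and has a finite hierarchy. This applies to all LOT groups and all classical knot groups.
\end{abstract}

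\maketitle

\section{Introduction}

A group has a finite hierarchy if it can be assembled from the trivial group in finitely many steps, each of which forms the fundamental group of a finite graph of groups with finitely generated edge groups. Much of what is known about torsion-free one-relator groups and irreducible $3$-manifolds with boundary is proved by induction along a hierarchy, that of Magnus and Moldavanskii in the first case and that of Haken in the second. Recent instances are the coherence of one-relator groups \cite{jali} and the virtual specialness of the hyperbolic ones \cite{oa}. The finiteness of these two hierarchies comes from special features, namely the length of a single relator and the theory of normal surfaces.

Two conditions on a $2$-complex $X$ have been proposed as a common setting for these examples. One is Wise's non-positive immersion property \cite{wi2}, which requires every compact connected complex immersed in $X$ to be contractible or to have non-positive Euler characteristic. The other is the vanishing of $b_2^{(2)}(X)$, the second $L^2$-Betti number of the universal cover. For finite $X$ this says that the universal cover has no nonzero square-summable $2$-cycle. Conjectures of Gromov and Wise predict that both conditions define the same class of two-dimensional groups, and that these groups are coherent, that is, their finitely generated subgroups are finitely presented (see \cite[Section 16]{wi1} and \cite[Conjecture 1.1]{fls}).

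Jaikin-Zapirain and Linton proved that a locally indicable group of cohomological dimension two with $b_2^{(2)}=0$ is homologically coherent \cite[Theorem 1.2]{jali}. They also showed how to upgrade this to coherence when a hierarchy is already known. Stronger conclusions have been obtained under residual hypotheses. Such a group is virtually free-by-cyclic if it is hyperbolic and virtually special \cite{kl} or, more generally, finitely generated and virtually RFRS \cite{fi}. It is free-by-(poly-$\Z$) if it is finitely generated and residually poly-$\Z$ \cite{fs}. In general, homological coherence and local indicability allow one to split any nontrivial finitely generated subgroup as an HNN extension, and then to split the base group again. The difficulty is to make such a process stop. Our main result is that suitable splittings do terminate, with no further hypothesis.

\begin{thmA}
Let $G$ be the fundamental group of a connected $2$-complex $X$ with $b_2^{(2)}(X)=0$ or, more generally, a locally indicable group with $\cd_\Q G\leq 2$ and $b_2^{(2)}(G)=0$. Then every finitely generated subgroup of $G$ has a finite hierarchy.
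\end{thmA}

The following consequence contains the implication $(2)\Rightarrow(1)$ of \cite[Conjecture 1.1]{fls}.

\begin{corA}
Let $G$ be as in Theorem \ref{main}. Then every finitely generated subgroup of $G$ has a finite classifying space, has finite asymptotic dimension and is semistable at infinity. In particular, every group of geometric dimension at most two with $b_2^{(2)}=0$ is coherent.
\end{corA}

To prove termination we measure the complexity of a cocycle, rather than that of a group or a complex. The rational group algebra of a locally indicable group $\Gamma$ embeds in its Linnell division ring $\D$ \cite{jla}. We prove the following analogue of Stallings' theorem on ends, which holds in any dimension.

\begin{thmB}
Let $\Gamma$ be a locally indicable group whose finitely generated subgroups are of type $\FP_2(\Q)$, and let $M$ be $\D$ or $\D/\Q\Gamma$. If $H\leq\Gamma$ and $\xi\in H^1(H;M)$, then every finitely generated subgroup of $H$ has a finite hierarchy over the subgroups on which $\xi$ vanishes.
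\end{thmB}

When $b_2^{(2)}=0$, the obstruction to having cohomological dimension one lifts to finitely many classes with coefficients in $\D/\Q\Gamma$. Their hierarchy therefore ends in free groups. Several ingredients have antecedents. The induction on elements of $\D$ is a variant of that of Hughes \cite{hu} and Dicks, Herbera and S\'anchez \cite{dhs}, also used in \cite{jla}. Series expansions in $\D$ were applied to fibring by Kielak \cite{ki}, and to lowering cohomological dimension by Fisher \cite{fi}. The passage from actions on trees to finite splittings is due to Dunwoody (see \cite[Chapter VI]{dd} and \cite[Section 4]{jali}).

Our application concerns the generalized Wirtinger presentations of Barreto and Minian \cite{bam1,bam2}. They have $n$ generators and $k$ relators, and their abelianization is free of rank $n-k>0$. Barreto and Minian proved local indicability and non-positive immersions under a combinatorial condition, weak concatenability. Their examples satisfy the hypothesis of Theorem \ref{main} (Example \ref{concat}). Our last theorem needs no condition on the relators. We write $G^{(\omega)}$ for the intersection of the derived series of $G$.

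\begin{thmC}
Let $G$ be the group of a generalized Wirtinger presentation. Then $G^{(\omega)}$ is perfect and is the normal closure of a finite set. The quotient $G/G^{(\omega)}$ is coherent, has cohomological dimension at most two and has a finite hierarchy.
\end{thmC}

Strebel showed that the transfinite derived series of these groups stops at $0$, $1$, $2$ or a limit ordinal, and that the final quotient has cohomological dimension at most two \cite{st}. Theorem \ref{wirtinger} shows that this ordinal is at most $\omega$ and that the quotient is finitely presented. For the rational derived series of one-relator groups, the analogous facts were proved by Linton \cite{li}.

\section{Hierarchies and the Linnell division ring}

Groups are countable, $2$-complexes are combinatorial, and actions on trees have no inversions. A family of subgroups of a group is a collection closed under conjugation and passage to subgroups.

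\begin{definition}
Let $\F$ be a family of subgroups. A finitely generated subgroup $K$ has a hierarchy of length $0$ over $\F$ if $K\in\F$. It has a hierarchy of length at most $n$ over $\F$ if it is the fundamental group of a finite graph of finitely generated groups whose vertex groups have hierarchies of length at most $n-1$ over $\F$. We omit $\F$ when it consists of the trivial subgroup. We denote by $\HH\F$ the family of subgroups all of whose finitely generated subgroups have a finite hierarchy over $\F$.
\end{definition}

Suppose that a group $K$ of type $\FP_2(\Q)$ acts freely and cocompactly on a connected graph $Y$. By Schanuel's lemma, $H_1(Y;\Q)$ is a finitely generated $\Q K$-module. We can therefore attach finitely many free orbits of $2$-cells to $Y$ to obtain a complex $W$ with $H_1(W;\Q)=0$. We call $W$ a \emph{filling} of $Y$. The first lemma is Dunwoody's resolution argument.

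\begin{lemma}\label{tracks}
Let $K$ be a group of type $\FP_2(\Q)$ acting on a tree $T$. Then $K$ is the fundamental group of a finite graph of finitely generated groups in which each vertex group fixes a vertex of $T$.
\end{lemma}

\begin{proof}
Let $W$ be a filling of a Cayley graph of $K$. After an equivariant subdivision there is an equivariant simplicial map $W\to T$. Cut $W$ along the components of the preimages of the midpoints of edges. These components are two-sided and $H^1(W;\Q)=0$, so the dual graph is a tree, on which $K$ acts cocompactly. The stabilizers of the components and of the complementary pieces act freely and cocompactly on connected complexes, so they are finitely generated. Each piece determines a vertex of $T$, which its stabilizer fixes.
\end{proof}

\begin{lemma}\label{closure}
Let $\F$ and $\F'$ be families in a group whose finitely generated subgroups are of type $\FP_2(\Q)$, and let $K$ be a subgroup.
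\begin{enumerate}
\item If $K$ acts on a tree with vertex stabilizers in $\HH\F$, then $K\in\HH\F$.
\item If a homomorphism $K\to\Z$ has kernel in $\HH\F$, then $K\in\HH\F$.
\item If $K\in\HH\F\cap\HH\F'$, then $K\in\HH(\F\cap\F')$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply Lemma \ref{tracks} to each finitely generated subgroup of $K$. Part (2) is the case of an action on a line. For (3), take a hierarchy over $\F$ of a finitely generated subgroup, and continue it with hierarchies over $\F'$ of its terminal groups.
\end{proof}

From now on $\Gamma$ is locally indicable: each nontrivial finitely generated subgroup maps onto $\Z$. Let $\U(\Gamma)$ be the algebra of affiliated operators \cite[Chapter 8]{lu}. For $H\leq\Gamma$ let $\D_H$ be the division closure of $\Q H$ in $\U(\Gamma)$, and put $\D=\D_\Gamma$. We use the following facts, the first of which is the theorem of Jaikin-Zapirain and L\'opez-\'Alvarez \cite{jla} (see \cite[Section 2.3]{jali} for both).
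\begin{itemize}
\item[(D1)] $\D_H$ is a division ring which depends only on $H$, and $b_n^{(2)}(H)=\dim_{\D_H}H_n(H;\D_H)$.
\item[(D2)] The multiplication map $\D_H\otimes_{\Q H}\Q\Gamma\to\D$ is injective. In particular, $\D_H\cap\Q\Gamma=\Q H$.
\end{itemize}

Let $\varphi:H\to\Z$ be a homomorphism with kernel $N$. If $\varphi\neq0$, then by (D2) the subring generated by $\D_N$ and $H$ is a skew Laurent polynomial ring over $\D_N$. It is an Ore domain with division ring of fractions $\D_H$, so $\D_H$ embeds in the corresponding ring of Laurent series. Thus each $d\in\D_H$ has an expansion
$$d=\sum_{i\geq i_0}d^{[i]},$$
where $d^{[i]}\in\D_Nh$ if $\varphi(h)=i$, and $d^{[i]}=0$ if $i\notin\varphi(H)$. We call the elements $d^{[i]}\in\D_H$ the \emph{$\varphi$-components} of $d$. If $\varphi=0$, we put $d^{[0]}=d$ and $d^{[i]}=0$ for $i\neq0$.

The map $d\mapsto d^{[i]}$ is left $\D_N$-linear and preserves $\Q H$. Moreover, $(hd)^{[i]}=h\,d^{[i-\varphi(h)]}$ for $h\in H$. If $K\leq H$ and $d\in\D_K$, the components of $d$ for $\varphi$ and for $\varphi|_K$ agree, since the two expansions are ring homomorphisms which agree on $\Q K$.

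\begin{definition}
We define subsets $\A_\alpha\subseteq\D$, indexed by ordinals. Put $\A_0=\{0\}$. For $\alpha>0$, let $\A_\alpha$ consist of the elements $ga$, where $g\in\Gamma$ and $a\in\D_S$ for a finitely generated $S\leq\Gamma$ with the following property: for every nonzero $\varphi:S\to\Z$, all the $\varphi$-components of $a$ lie in $\bigcup_{\beta<\alpha}\A_\beta$.

The \emph{complexity} $\kappa(d)$ is the least $\alpha$ with $d\in\A_\alpha$. A \emph{source} of $a\neq 0$ is a finitely generated subgroup $S$ such that $a\in\D_S$ and $\kappa(a^{[i]})<\kappa(a)$ for every nonzero $\varphi:S\to\Z$ and every $i$.
\end{definition}

The sets $\A_\alpha$ are invariant under left multiplication and conjugation by $\Gamma$, and hence under right multiplication. So a nonzero element which has a complexity can be written both as $ga$ and as $a'g$, where $g\in\Gamma$ and where $a$ and $a'$ have sources and the same complexity. Taking $S=1$ shows that $\A_1$ contains the rational multiples of the elements of $\Gamma$. The next result is the form of the Hughes induction \cite{hu,dhs} that we need.

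\begin{proposition}\label{complexity}
Every element of $\D$ has a complexity.
\end{proposition}

\begin{proof}
Let $\A=\bigcup_\alpha\A_\alpha$. It suffices to show that $\A$ is closed under sums, products and inverses of nonzero elements. Note that if $U$ is finitely generated, an element of $\D_U$ lies in $\A$ as soon as its components for all nonzero $\varphi:U\to\Z$ do.

Let $x,y\in\A$ be nonzero. We show that $x+y\in\A$ by induction on $(\kappa(x),\kappa(y))$ in the product order. After multiplying by a group element, we may write $x=a$ and $y=hb$, where $a$ and $b$ have sources $S$ and $S'$. For a nonzero $\varphi:\langle S,S',h\rangle\to\Z$ we have
$$(x+y)^{[i]}=a^{[i]}+h\,b^{[i-\varphi(h)]}.$$
The two summands have complexities at most $\kappa(x)$ and $\kappa(y)$. If $\varphi$ is nonzero on $S$ or on $S'$, one inequality is strict and the induction hypothesis applies. Otherwise $\varphi(h)\neq0$, and each component is $x$, $y$ or $0$.

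Products are treated by the same induction. We may assume that $x$ and $y$ have sources $S$ and $S'$. A nonzero $\varphi:\langle S,S'\rangle\to\Z$ is nonzero on one of them. Each component of $xy$ is then a finite sum of products $x^{[i]}y^{[l]}$ to which the induction hypothesis applies. Hence $\A$ is a subring containing $\Q\Gamma$.

Finally, let $a$ have source $S$ and let $\varphi:S\to\Z$ be nonzero. The components of $a^{-1}$ lie in the ring generated by the components of $a$ and the inverse of the lowest nonzero one. By induction on $\kappa(a)$, this inverse lies in $\A$. Therefore $a^{-1}\in\A$.
\end{proof}

\section{Cohomology classes that vanish along a hierarchy}

In this section $\Gamma$ is locally indicable and its finitely generated subgroups are of type $\FP_2(\Q)$. We let $R$ be either $0$ or $\Q\Gamma$, and regard $\D/R$ as a left $\Gamma$-module. Classes in $H^1$ are represented by crossed homomorphisms, which satisfy $x(hh')=x(h)+hx(h')$. The coboundaries are the maps $h\mapsto(h-1)p$.

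\begin{definition}
Let $H\leq\Gamma$ and $\xi\in H^1(H;\D/R)$. Let $\F(\xi)$ be the family of subgroups of $H$ on which $\xi$ restricts to zero. We say that $\xi$, or a crossed homomorphism representing it, \emph{vanishes along a hierarchy} if $H\in\HH\F(\xi)$.
\end{definition}

This property passes to subgroups. It is also preserved by conjugation by $\gamma\in\Gamma$, which takes a crossed homomorphism $x$ on $H$ to the map $h\mapsto\gamma x(\gamma^{-1}h\gamma)$ on $\gamma H\gamma^{-1}$.

A crossed homomorphism may have infinitely many nonzero components. The next lemma shows that they can nevertheless be treated one at a time.

\begin{lemma}\label{components}
Let $L\leq\Gamma$, let $\varphi:L\to\Z$ have kernel $N$, and let $B\leq N$ be finitely generated. Let $x:B\to\D_L$ be a function which is a crossed homomorphism modulo $R$. Then so is each $x^{[i]}:h\mapsto x(h)^{[i]}$.

Suppose that every $x^{[i]}$, taken modulo $R$, vanishes along a hierarchy. If $R=\Q\Gamma$, suppose also that every class in $H^1(B;\D)$ does. Then $x$, taken modulo $R$, vanishes along a hierarchy.
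\end{lemma}

\begin{proof}
By (D2), the components of an element of $R\cap\D_L$ lie in $R$. This proves the first assertion. Let $U\subseteq\D_L$ be the left $\D_N$-span of the values of $x$ on a finite generating set of $B$. It is finite-dimensional and $B$-invariant. After changing the values of $x$ by elements of $R\cap\D_L$, we may assume that they all lie in $U$. Consider the $\D_N$-linear truncations $\tau_k(u)=\sum_{|i|\leq k}u^{[i]}$.

Suppose that $R=0$. The kernels of the maps $\tau_k|_U$ decrease and have trivial intersection, so some $\tau_k|_U$ is injective. Choose a $\D_N$-linear map $\rho:\D\to U$ such that $\rho\tau_k$ is the identity on $U$. If $x^{[i]}$ is a coboundary on $K\leq B$ for all $|i|\leq k$, then there is $q\in\D$ with $\tau_kx(h)=(h-1)q$ for $h\in K$. Hence $x(h)=(h-1)\rho(q)$ on $K$. The result follows from Lemma \ref{closure}(3).

Suppose that $R=\Q\Gamma$. Let $U_0\subseteq U$ be the subspace of elements with finitely many nonzero components. Choose $k$ so that $\tau_k$ is the identity on $U_0$. Since $U\cap R\subseteq\Q L$, we have $U\cap R\subseteq U_0$, and so $x$ induces a crossed homomorphism $\bar x:B\to U/U_0$. Its coordinates in a $\D_N$-basis are finitely many crossed homomorphisms into $\D_N$, which is a direct summand of $\D$ as a $B$-module. By the hypotheses and Lemma \ref{closure}(3), it suffices to show that $x$ is a coboundary modulo $R$ on any $K\leq B$ on which $\bar x$ is a coboundary and the $x^{[i]}$ with $|i|\leq k$ are coboundaries modulo $R$.

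For such a $K$ there are $p\in U$ and $q\in\D$ with
$$x(h)-(h-1)p\in U_0\quad\text{and}\quad\tau_kx(h)\equiv(h-1)q\pmod R\qquad(h\in K).$$
The first element is fixed by $\tau_k$. Hence $x(h)\equiv(h-1)(p-\tau_kp+q)\pmod R$.
\end{proof}

We now introduce the objects on which the induction is carried out.

\begin{definition}
A \emph{labelled complex} consists of the following data.
\begin{enumerate}
\item A subgroup $G\leq\Gamma$ acting freely on a $2$-complex $W$, not necessarily connected, such that $H_1(W;\Q)=0$ and each edge lies on finitely many $2$-cells. The edges are oriented $G$-invariantly.
\item A finite list of \emph{terms} $(e_j,a_j,S_j)$, where $e_j$ is an edge of $W$ and $a_j$ is a nonzero element of $\D$ with source $S_j\leq G$. Repetitions are allowed.
\end{enumerate}
We require that the $G$-equivariant $1$-cochain
\begin{equation}\label{cochain}
c(e)=\sum_{(g,j)\,:\ g\in G,\ ge_j=e}ga_j
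\end{equation}
be a cocycle modulo $R$, that is, $c(\partial\sigma)\in R$ for each $2$-cell $\sigma$.
\end{definition}

Since $H_1(W;\Q)=0$, the sum of $c$ along any closed path lies in $R$. Suppose that $H\leq G$ preserves a component $W_0$ of $W$, and choose a vertex $v\in W_0$. Summing $c$ along a path from $v$ to $hv$ defines a crossed homomorphism $H\to\D/R$. Its class does not depend on $v$, and we call it the class of $c$ on $(H,W_0)$.

Two edges are \emph{near} if they are equal or lie on the boundary of a common $2$-cell. A \emph{contact} is a triple $(j,l,g)$, with $g\in G$, such that $e_j$ and $ge_l$ are near. There are finitely many contacts. The \emph{size} of a labelled complex is the pair consisting of the multiset of ordinals $\kappa(a_j)$ and the number of contacts. We compare multisets by the natural sums $\bigoplus_j\omega^{\kappa(a_j)}$, so a multiset decreases when an entry is replaced by finitely many smaller ones, possibly none. Sizes are ordered lexicographically. This is a well-ordering.

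\begin{ej}
Let $\Gamma=G=\langle x,y\mid xyx^{-1}y^{-1}\rangle$ act on the square tiling $W$ of the plane. The element $a=(x-1)^{-1}$ has the expansions $-1-x-x^2-\cdots$ and $x^{-1}+x^{-2}+\cdots$. It has complexity $2$ and source $\langle x\rangle$. Place it on the $y$-edge at the origin. The resulting cochain takes the value $(x-1)a=1$ on the boundary of the basic square, so we obtain a labelled complex for $R=\Q\Gamma$. Its class vanishes on $\langle x\rangle$, the base of an HNN splitting of $\Gamma$.
\end{ej}

\begin{thm}\label{cocycles}
Let $\Gamma$ be a locally indicable group whose finitely generated subgroups are of type $\FP_2(\Q)$, and let $M$ be $\D$ or $\D/\Q\Gamma$. If $H\leq\Gamma$ and $\xi\in H^1(H;M)$, then every finitely generated subgroup of $H$ has a finite hierarchy over the subgroups on which $\xi$ vanishes.
\end{thm}

\begin{proof}
We run the argument first for $R=0$ and then for $R=\Q\Gamma$, so the additional hypothesis of Lemma \ref{components} is available when it is needed.

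We begin with a construction. Suppose that $K\leq\Gamma$ acts freely and cocompactly on a connected $2$-complex $W'$ with $H_1(W';\Q)=0$. Let $c'$ be a $K$-equivariant $\D$-valued cochain on $W'$ which is a cocycle modulo $R$. Choose representatives $f$ of the orbits of edges, and write each $c'(f)$ as a finite sum of nonzero elements. By Proposition \ref{complexity}, each summand has the form $\gamma a$, where $\gamma\in\Gamma$ and $a$ has a source $S$. The terms $(\gamma^{-1}f,a,S)$ make $\Gamma\times_KW'$ a labelled complex with group $\Gamma$. Its cochain restricts to $c'$ on the component $W'$, and its multiset consists of the complexities of the summands. We call it the \emph{induced} labelled complex.

We may assume that $H$ is finitely generated. Then $\xi$ is represented by such a cochain on a filling of a Cayley graph of $H$. It therefore suffices to prove the following statement, and we do so by induction on the size.

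\smallskip
\emph{In any labelled complex, the class of $c$ on $(H,W_0)$ vanishes along a hierarchy, for every component $W_0$ and every $H\leq G$ preserving $W_0$.}
\smallskip

Let $L\leq G$ be generated by the sources $S_j$ and the elements $g$ which occur in contacts. It is finitely generated, and
\begin{equation}\label{coset}
gL=g'L\quad\text{whenever $ge_j$ and $g'e_l$ are near.}
\end{equation}
Let $c_L$ be the cochain obtained by restricting the sum \eqref{cochain} to $g\in L$. It is $L$-equivariant and takes values in $\D_L$. By \eqref{coset}, $c_L(\partial\sigma)$ is either $c(\partial\sigma)$ or $0$ for each $2$-cell $\sigma$. So $c_L$ is a cocycle modulo $R$.

\medskip\noindent
\emph{Step 1: the statement holds for $c_L$ and subgroups of $L$.}
This is clear if $L=1$. Otherwise choose an epimorphism $\varphi:L\to\Z$, with kernel $N$, and an element $t\in L$ with $\varphi(t)=1$. The components $c^{[i]}(e)=c_L(e)^{[i]}$ are $N$-equivariant cocycles modulo $R$, and $c^{[i]}(e)=t^ic^{[0]}(t^{-i}e)$. Thus the class of $c^{[i]}$ on $(B,W_0)$ is conjugate to that of $c^{[0]}$ on $(t^{-i}Bt^i,t^{-i}W_0)$.

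By Lemmas \ref{closure}(2) and \ref{components}, it now suffices to prove that the class of $c^{[0]}$ on $(B,W_0)$ vanishes along a hierarchy, for every component $W_0$ and every finitely generated $B\leq N$ preserving it. We have
\begin{equation}\label{zero}
c^{[0]}(e)=\sum_{(g,j)\,:\ g\in L,\ ge_j=e}g\,a_j^{[-\varphi(g)]}.
\end{equation}

Suppose first that $\varphi$ vanishes on every $S_j$. Then $c^{[0]}$ is the cochain of the labelled complex with group $N$, complex $W$ and the same terms. Since $\varphi\neq0$, some contact $(j,l,g)$ has $g\notin N$. So the multiset is unchanged and there are fewer contacts, and the induction hypothesis applies.

Suppose now that $\varphi$ is nonzero on some $S_j$. Choose a finite connected subgraph $Y\subseteq W_0$ containing a vertex and its translates by a finite generating set of $B$. Let $K$ be generated by the finitely many $n\in N$ with $nY\cap Y\neq\emptyset$. Then $B\leq K$, and $K$ acts freely and cocompactly on the connected graph $KY\subseteq W_0$. Moreover, edges of $KY$ which lie in the same $N$-orbit lie in the same $K$-orbit.

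Let $W'$ be a filling of $KY$. The sum of $c^{[0]}$ along any closed path lies in $R$, so $c^{[0]}$ defines a cocycle modulo $R$ on $W'$. Form the induced labelled complex, using the nonzero summands of \eqref{zero} on representatives of the $K$-orbits of edges. An index $j$ contributes to it as follows.
\begin{itemize}
\item If $\varphi(S_j)=0$, a nonzero summand with index $j$ occurs only on edges of $Ne_j$. At most one representative lies in this orbit. So $j$ contributes at most one term, of complexity $\kappa(a_j)$.
\item If $\varphi(S_j)\neq0$, then $j$ contributes finitely many terms, all of complexity less than $\kappa(a_j)$.
\end{itemize}
The second case occurs, so the multiset decreases. The induction hypothesis, applied to $B$ and the component $W'$, completes Step 1.

\medskip\noindent
\emph{Step 2: the statement holds for $c$.}
Let $H\leq G$ preserve $W_0$. Call an edge of $W_0$ \emph{active} if it lies in some orbit $Ge_j$. Nearness generates an equivalence relation on the active edges. For an equivalence class $\Lambda$, let $W_\Lambda$ be the union of the edges of $\Lambda$ and the boundaries of the $2$-cells on which they lie. This is a connected graph whose active edges are exactly those of $\Lambda$.

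Define a bipartite graph $T$. Its vertices are the classes $\Lambda$ and the components $Z$ of the graph obtained from the $1$-skeleton $W_0^{(1)}$ by deleting the open active edges. Join $\Lambda$ to $Z$ by one edge when $W_\Lambda$ meets $Z$. The group $H$ acts on $T$, and we claim that $T$ is a tree.

Let $\pi:W_0^{(1)}\to T$ collapse each $Z$ to the corresponding vertex and send each active edge to the path of length two through its class. Then $\pi$ maps $W_\Lambda$ onto the star of $\Lambda$. In particular $T$ is connected, and the boundary of each $2$-cell has null-homotopic image. As $H_1(W_0;\Q)=0$, the map $\pi$ is zero on rational first homology. On the other hand, any path $Z,\Lambda,Z'$ is homotopic, relative to its endpoints, to the image of a path in $W_\Lambda$. Such paths can be joined inside the graphs $Z$, so $\pi$ is surjective on fundamental groups. Hence $H_1(T;\Q)=0$, which proves the claim.

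The cochain $c$ is zero on each $Z$, so its class vanishes on the stabilizer of $Z$. Consider the stabilizer $H_\Lambda$ of a class $\Lambda$. By \eqref{coset}, the elements $g$ with $ge_j\in\Lambda$ for some $j$ lie in a single coset $\gamma L$. It follows that $H_\Lambda\leq\gamma L\gamma^{-1}$ and that $c(e)=\gamma c_L(\gamma^{-1}e)$ for all edges $e$ of $W_\Lambda$. The class of $c$ on $H_\Lambda$ can be computed with paths in $W_\Lambda$. It is therefore conjugate to the class of $c_L$ on $(\gamma^{-1}H_\Lambda\gamma,\gamma^{-1}W_0)$, which vanishes along a hierarchy by Step 1. Lemma \ref{closure}(1) completes the proof.
\end{proof}

\section{Hierarchies for two-dimensional groups}

For a connected $2$-complex $X$ with fundamental group $G$, the number $b_2^{(2)}(X)$ is the $\U(G)$-dimension of $H_2(X;\U(G))$. We first check that the fundamental groups in Theorem \ref{main} satisfy its algebraic hypotheses. This is an application of Howie's towers \cite{h1}. Under the Atiyah conjecture, local indicability was obtained in \cite{jali}.

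\begin{lemma}\label{indicable}
If $b_2^{(2)}(X)=0$, then $X$ is aspherical and $G=\pi_1X$ is locally indicable.
\end{lemma}

\begin{proof}
Put $\U=\U(G)$. A submodule of a free $\U$-module with dimension zero is trivial, since $\U$ is von Neumann regular and the dimension is faithful on projective modules \cite[Chapter 8]{lu}. So $H_2(X;\U)=0$. As $\Z G\subseteq\U$, the universal cover has no nonzero $2$-cycles, and $X$ is aspherical.

Let $H\leq G$ be finitely generated with finite abelianization. It is a quotient of a finitely presented group with finite abelianization. So there is a finite connected $2$-complex $Y_0$ with $H^1(Y_0;\Z)=0$ and a map $Y_0\to X$ with image $H$ on fundamental groups. After subdivision, take a maximal tower lift \cite[Section 3]{h1}. This factors the map through a finite connected complex $Y$ with $H^1(Y;\Z)=0$, where $Y\to X$ is a composite of inclusions of subcomplexes and infinite cyclic coverings.

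Pull back the local system $\U$ along the tower. The vanishing of $H_2(-;\U)$ passes to subcomplexes. It also passes to an infinite cyclic cover with deck group $\langle\tau\rangle$. Indeed, a $2$-cycle $z$ in the cover projects to zero, so $z=(\tau-1)z'$. The chain $z'$ is again a cycle because $\tau-1$ is injective on chains, and a finite chain divisible by all powers of $\tau-1$ is zero. Hence $H_2(Y;\U)=0$ and
$$1\leq\chi(Y)\leq\dim_\U H_0(Y;\U)\leq 1/|H|.$$
Therefore $H$ is trivial.
\end{proof}

The next lemma is the homological coherence argument of \cite[Section 3]{jali}, which we recall with rational coefficients.

\begin{lemma}\label{relation}
Let $G$ be locally indicable, with $\cd_\Q G\leq2$ and $b_2^{(2)}(G)=0$. Let $H\leq G$ be finitely generated, with augmentation ideal $I\subseteq\Q H$, and let
\begin{equation}\label{sequence}
0\to P\to F\to I\to0
\end{equation}
be exact, with $F$ free of finite rank. Then $\D_H\otimes_{\Q H}P\to\D_H\otimes_{\Q H}F$ is injective, and $P$ is finitely generated and projective. In particular, $H$ is of type $\FP_2(\Q)$.
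\end{lemma}

\begin{proof}
The kernel of the map is $H_2(H;\D_H)=H_2(G;\D_H\otimes_{\Q H}\Q G)$. By (D2) and the bound on the dimension, this embeds in $H_2(G;\D_G)=0$. The module $P$ is projective since $\cd_\Q H\leq2$. Write it as a direct summand of a free module. As $\D_H\otimes_{\Q H}P$ is finite-dimensional, $P$ involves only finitely many coordinates. So it is a summand of a free module of finite rank.
\end{proof}

\begin{thm}\label{main}
Let $G$ be the fundamental group of a connected $2$-complex $X$ with $b_2^{(2)}(X)=0$ or, more generally, a locally indicable group with $\cd_\Q G\leq 2$ and $b_2^{(2)}(G)=0$. Then every finitely generated subgroup of $G$ has a finite hierarchy.
\end{thm}

\begin{proof}
By Lemma \ref{indicable}, the first case is contained in the second. Let $H\leq G$ be finitely generated. By Lemma \ref{relation}, Theorem \ref{cocycles} applies with $\Gamma=H$ and $\D=\D_H$.

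Let $u\in\operatorname{Ext}^1_{\Q H}(I,P)=H^2(H;P)$ be the class of \eqref{sequence}, and choose a split injection $\iota:P\to(\Q H)^k$. Since $\D\otimes P\to\D\otimes F$ is an injection of $\D$-vector spaces, $\iota$ extends to a $\Q H$-linear map $F\to\D^k$. This gives a morphism from \eqref{sequence} to the sequence
$$0\to(\Q H)^k\to\D^k\to(\D/\Q H)^k\to0.$$
Let $\theta:I\to(\D/\Q H)^k$ be the induced map, and let $\xi$ be the class of the crossed homomorphism $h\mapsto\theta(h-1)$. The connecting homomorphism of the second sequence takes $\xi$ to $\pm\iota_*u$.

Apply Theorem \ref{cocycles} to the $k$ coordinates of $\xi$. By Lemma \ref{closure}(3), $H$ has a finite hierarchy whose terminal groups $K$ satisfy $\xi|_K=0$. For such a $K$ we have $\iota_*u|_K=0$, and so $u|_K=0$ because $\iota$ is split. Since $\Q H$ is free over $\Q K$, we have $H^2(K;P)=\operatorname{Ext}^1_{\Q K}(I,P)$. Thus \eqref{sequence} splits over $\Q K$, and $0\to I\to\Q H\to\Q\to0$ is a projective resolution over $\Q K$.

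Hence $\cd_\Q K\leq1$. As $K$ is torsion-free, it is free by Dunwoody's theorem \cite{du}. A finitely generated free group is the fundamental group of a finite graph of trivial groups, so one more step completes the hierarchy.
\end{proof}

\begin{corollary}\label{coherent}
Let $G$ be as in Theorem \ref{main}. Then every finitely generated subgroup of $G$ has a finite classifying space, has finite asymptotic dimension and is semistable at infinity. In particular, every group of geometric dimension at most two with $b_2^{(2)}=0$ is coherent.
\end{corollary}

\begin{proof}
We show by induction on $n$ that, if $H\leq G$ has a hierarchy of length at most $n$, then each finitely generated $K\leq H$ has the three properties. This is clear for $n=0$. For $n>0$, apply Lemma \ref{tracks} to the action of $K$ on the tree of the first splitting of $H$. It writes $K$ as a finite graph of finitely generated groups, each conjugate into a vertex group of that splitting. The induction hypothesis applies to all these vertex and edge groups. A graph of finite classifying spaces gives a finite classifying space for $K$. Finite asymptotic dimension passes from the vertex groups to $K$ by \cite{bd}. Semistability passes from finitely presented vertex groups to $K$ when the edge groups are finitely generated, by \cite{mt}.
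\end{proof}

\begin{remark}
If an infinite group $G$ has a presentation $\pe$ with $n$ generators and $k$ relators, its presentation complex $\kp$ satisfies $b_2^{(2)}(\kp)=1+b_1^{(2)}(G)-(n-k)$. So Theorem \ref{main} applies whenever $n-k=1+b_1^{(2)}(G)$. In particular, every group of deficiency one with $b_1^{(2)}=0$ has a finite hierarchy.
\end{remark}

\begin{remark}
The proof gives no explicit bound on the length of the hierarchy, and it does not control the distortion of the edge groups. In particular, it does not by itself solve the word problem for these groups, or show that the hyperbolic ones are virtually special.
\end{remark}

\section{Generalized Wirtinger presentations and LOTs}

Let $\pe=\langle a_1,\ldots,a_n\mid r_1,\ldots,r_k\rangle$ be a generalized Wirtinger presentation of a group $G$. We only use that $H_1(G)$ is free abelian of rank $n-k$, which implies that $H_2(\kp;\mathbb F)=0$ for every field $\mathbb F$. Let $J=(\partial r_i/\partial a_j)$ be the Fox matrix. Acting on row vectors, it represents the second boundary map of any regular cover of $\kp$.

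\begin{ej}\label{concat}
Let $\varphi:G\to\Z$ be an epimorphism, and let $m_i$ be the least value of $\varphi$ on the prefixes of $r_i$. The multiset of minima of $r_i$, in the sense of \cite{bam1,bam2}, has a signed copy of the generator $a$ for each term of weight $m_i$ in $\partial r_i/\partial a$. If the relators are weakly concatenable then, after reordering them, there are generators $x_1,\ldots,x_k$ such that $(\partial r_i/\partial x_j)^{[m_i]}$ is zero for $i<j$ and has nonzero augmentation for $i=j$. Moreover, $G$ is locally indicable \cite[Theorem 2.18]{bam1}.

Let $0\neq z\in\D_G^k$. For $z_i\neq0$, let $\nu_i$ be the degree of its lowest nonzero component, and let $j$ be the largest index minimizing $\nu_i+m_i$. The component of degree $\nu_j+m_j$ of $\sum_iz_i\,\partial r_i/\partial x_j$ is $z_j^{[\nu_j]}(\partial r_j/\partial x_j)^{[m_j]}\neq0$. Hence $zJ\neq0$ and $b_2^{(2)}(\kp)=0$. So Theorem \ref{main} and Corollary \ref{coherent} apply to $G$.
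\end{ej}

For arbitrary relators we work with the solvable covers of $\kp$. Howie and Schneebeli proved that locally indicable groups are conservative \cite{hs}: if a $2$-complex has trivial second homology over a field, then so does every regular cover with locally indicable deck group. By the universal coefficient theorem, such covers of $\kp$ have torsion-free first homology. It follows by induction, as in \cite{st}, that each $Q_m=G/G^{(m)}$ has a finite normal series with torsion-free abelian factors. Hence $Q_m$ is locally indicable, and $\Q Q_m$ is an Ore domain with division ring of fractions $\D_m=\D_{Q_m}$. The group $Q=G/G^{(\omega)}$ is residually locally indicable, and so it is locally indicable.

By the approximation theorem for amenable quotients \cite{dlmsy}, the rank over $\D_Q$ of a matrix over $\Q Q$ is the limit of its ranks over the rings $\D_m$. Fix a nonprincipal ultrafilter on the indices $m$; ``almost all'' will refer to it. A division ring generated by $\Q Q$ is determined by the ranks of the matrices over $\Q Q$ \cite[Section 7.2]{co}. So the natural map from $\Q Q$ to the ultraproduct of the $\D_m$ extends to an embedding of $\D_Q$, which we write as $d\mapsto(d_m)_m$.

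\begin{lemma}\label{polynomial}
Let $d\in\D_Q$. If $d_m\in\Q Q_m$ for almost all $m$, then $d\in\Q Q$.
\end{lemma}

\begin{proof}
We use induction on $\kappa(d)$. We may assume that $d$ is nonzero and has a source $S$. If $S=1$, then $d\in\Q$. Otherwise the image $S_m$ of $S$ in $Q_m$ is nontrivial for some $m$. So there is an epimorphism $\varphi:S\to\Z$ which factors through $S_m$ for all large $m$. Let $N$ be its kernel and $N_m$ the image of $N$ in $Q_m$. The embedding takes $\D_S$ and $\D_N$ into the ultraproducts of the $\D_{S_m}$ and the $\D_{N_m}$, since these are division rings containing $\Q S$ and $\Q N$.

Write $pd=q$, where $p$ and $q$ are nonzero skew Laurent polynomials over $\D_N$. For almost all $m$, the elements $p_m$ and $q_m$ are Laurent polynomials over $\D_{N_m}$ with the same extreme degrees as $p$ and $q$, and $p_md_m=q_m$. By (D2) we also have $d_m\in\Q S_m$ for almost all $m$. Comparing extreme degrees, we see that the components of these $d_m$ vanish outside a finite interval which does not depend on $m$.

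The equation $pd=q$ determines the components of $d$ recursively from those of $p$ and $q$, and the same recursion applies to $d_m$. So for each $i$ we have $(d^{[i]})_m=(d_m)^{[i]}$ for almost all $m$. Thus $d$ has finitely many nonzero components. Each of them satisfies the hypothesis of the lemma and has smaller complexity, so it lies in $\Q Q$.
\end{proof}

\begin{thm}\label{wirtinger}
Let $G$ be the group of a generalized Wirtinger presentation. Then $G^{(\omega)}$ is perfect and is the normal closure of a finite set. The quotient $G/G^{(\omega)}$ is coherent, has cohomological dimension at most two and has a finite hierarchy.
\end{thm}

\begin{proof}
Let $X_m$ and $\hat X$ be the covers of $\kp$ with deck groups $Q_m$ and $Q$. Since $H_2(X_m;\Q)=0$, the rows of $J$ are independent over $\Q Q_m$. They are then independent over its Ore division ring $\D_m$, and so over $\D_Q$.

An element $g\in G^{(\omega)}$ determines a $1$-cycle $y\in(\Z Q)^n$ in $\hat X$. Since $g\in G^{(m+1)}$, the image $y_m$ of $y$ is a boundary in $X_m$, say $y_m=w_mJ$ with $w_m\in(\Z Q_m)^k$. So the matrix obtained by appending the row $y$ to $J$ has rank $k$ over each $\D_m$, and hence over $\D_Q$. Therefore $y=zJ$ for some $z\in\D_Q^k$. By independence of the rows, $z_m=w_m$ for almost all $m$. Lemma \ref{polynomial} gives $z\in(\Q Q)^k$.

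It follows that $H_1(\hat X;\Q)=0$. As $H_1(\hat X;\Z)$ is torsion-free, it vanishes, and $G^{(\omega)}$ is perfect. We also have $H_2(\hat X;\Z)=0$, so the chain complex of $\hat X$ is a free resolution of $\Z$ over $\Z Q$. Thus $\cd Q\leq2$ and $H_2(Q;\D_Q)=0$. By Theorem \ref{main} and Corollary \ref{coherent}, $Q$ has a finite hierarchy and is coherent. In particular it is finitely presented, so the kernel of $G\to Q$ is the normal closure of a finite set.
\end{proof}

\subsection*{Applications to LOTs}

The presentation of a labelled oriented tree (LOT), or of a labelled oriented forest, has a generator for each vertex and a relation for each edge, which conjugates one endpoint to the other by the label of the edge \cite{h2}. Its abelianization is free on the components, so it has rank $n-k$. The Wirtinger presentation of a knot in $S^3$, with one redundant relator removed, also has free abelianization of rank $n-k$. Theorem \ref{wirtinger} gives the following result.

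\begin{corollary}
Let $G$ be the group of a labelled oriented forest or of a knot in $S^3$. The largest residually solvable quotient of $G$ is finitely presented and has a finite hierarchy. Moreover, $G$ is residually solvable if and only if it has no nontrivial perfect subgroup, and in that case $G$ is coherent and has a finite hierarchy.
\end{corollary}

\end{document}
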